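\documentclass[11pt, a4paper]{article}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Lift}{Lift}
\DeclareMathOperator{\Dat}{Dat}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Otop}{\mathcal{O}^{\mathrm{top}}}
\newcommand{\Br}{\widehat{\mathrm{Br}}}
\newcommand{\Witt}{\mathbb{W}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\so}{\mathfrak{so}}
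\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bPsi}{\boldsymbol{\Psi}}
\newcommand{\btau}{\boldsymbol{\tau}}
\newcommand{\bxi}{\boldsymbol{\xi}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\theoremstyle{definition}
\newtheorem{mydef}[equation]{Definition}
\newtheorem{recall}[equation]{Recollection}
\newtheorem{construction}[equation]{Construction}

\begin{document}
\title{A sheaf of $\E_\infty$-rings on the moduli of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
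For every odd prime $p$ and every degree, we construct a sheaf of even periodic $\E_\infty$-rings on the $p$-local moduli stack of polarised K3 surfaces of finite height, whose formal group is the formal Brauer group. This is the K3 analogue of the Goerss--Hopkins--Miller theorem, and it covers all heights from $1$ to $10$. Szymik had constructed such $\E_\infty$-structures at ordinary points. The sheaf carries coherent $p$-adic Adams operations, and automorphism groups of polarised K3 surfaces act on its stalks. The main tool is a spectral moduli problem which supplements the enlarged formal Brauer group by a torsor under its exterior square, the latter being realised by the tempered cohomology of Eilenberg--MacLane spaces.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\addcontentsline{toc}{section}{Introduction}
\section*{Introduction}

A K3 surface $X$ has a one-dimensional formal group, the formal Brauer group $\Br_X$ of Artin and Mazur \cite{AM77}. In characteristic $p$, the height of this group is either infinite, in which case $X$ is called supersingular, or an integer between $1$ and $10$. The formal groups of elliptic curves have height at most $2$, and they lift to the sheaf of $\E_\infty$-rings which defines topological modular forms \cite{Beh14}. It is natural to ask for such a sheaf on the moduli of K3 surfaces. This problem was taken up by Szymik \cite{Szy10,Szy11}, and is among the open questions listed by Propp \cite{Pro18}.

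In this article we solve it at all odd primes. Fix an odd prime $p$ and an integer $d\geq 1$, which may be divisible by $p$. Write $\M$ for the moduli stack over $\Z_{(p)}$ of K3 surfaces with a primitive polarisation of degree $2d$, with the supersingular locus of its special fibre removed.

\begin{theoremalph}\label{thA}
There is a sheaf $\Otop$ of $\E_\infty$-rings on the small \'etale site of $\M$ with the following property. If $\Spec R\to\M$ is \'etale and classifies the K3 surface $X$, then $E=\Otop(\Spec R)$ is even and weakly periodic, and there are isomorphisms of rings and of formal groups
\[\pi_0E\simeq R,\qquad\qquad \Spf E^0(\mathbf{CP}^\infty)\simeq\Br_X,\]
natural in $\Spec R\to \M$.
\end{theoremalph}

The global sections of $\Otop$ form an $\E_\infty$-ring of \emph{topological K3 modular forms}. Its descent spectral sequence has $E_2$-page $H^s(\M,\omega^{\otimes t})$, where $\omega$ is the Hodge line bundle.

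The closest earlier results are Szymik's. In \cite{Szy10} he realises the local rings of $\M$ and their completions by homotopy commutative ring spectra. In \cite{Szy11} he uses Goerss--Hopkins obstruction theory to construct unique $\E_\infty$-structures at \emph{ordinary} points, so at height $1$, together with actions of tame automorphism groups. He leaves open both the passage to a sheaf and the higher heights. Th.\,\ref{thA} lets us drop both of his hypotheses from these existence statements.

\begin{theoremalph}\label{thB}
Let $(X,\xi)$ be a primitively polarised K3 surface of finite height over an algebraically closed field of odd characteristic. Its universal deformation ring and the formal Brauer group over this ring are realised by an even periodic $\E_\infty$-ring. The action of $\mathrm{Aut}(X,\xi)$ lifts to a coherent action on this $\E_\infty$-ring.
\end{theoremalph}

There are also stable Adams operations, as there are for elliptic cohomology.

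\begin{theoremalph}\label{thC}
The discrete group $\Z_p^\times$ acts coherently on the $p$-completion of $\Otop$, by automorphisms $\psi^k$ of sheaves of $\E_\infty$-rings which induce multiplication by $k^t$ on $\pi_{2t}$.
\end{theoremalph}

We make no claim about the prime $2$, the supersingular locus, or the uniqueness of $\Otop$.

The usual source of such sheaves is Lurie's theorem \cite{BL10,Lur18}, which requires a one-dimensional $p$-divisible group controlling the deformation theory. For a K3 surface of height $h$ the candidate is the enlarged formal Brauer group. This group has $21-h$ deformation parameters, whereas the unpolarised surface has $20$; see Nygaard--Ogus \cite{NO85}. Our starting point is that the missing number $h-1$ is the dimension of the exterior square of $\Br_X[p^\infty]$. Exterior squares have spectral lifts, namely the cohomology of the spaces $K(\Z/p^n,2)$, by work of Ravenel--Wilson, Hopkins--Lurie, and Lurie \cite{RW80,HL13,Lur19}. We use them to write down a spectral moduli problem along each height stratum, and we prove that it is representable.

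These local solutions must then be glued coherently. Here we define the pieces of a fracture diagram by moduli problems, and make the gluing coherent by letting a $p$-adic unit such as $-1$ act, so that unwanted terms are separated off by their weights. Davies \cite{Dav23} applies a similar principle to $K(1)$-local obstruction groups for topological modular forms. We use weights in two places. The action of $-1$ splits off a natural contraction map on exterior squares (Pr.\,\ref{contraction}), and it is this naturality which lets us compare different heights. The action of $\psi^2$ then provides the arithmetic gluing map.

\subsection*{Outline}

The first section collects background, the second sets up the moduli problem, and the third solves it.
\begin{itemize}
\item In \S\ref{secreal}, we define what it means for a moduli problem to realise a $p$-adic ring, and give criteria for ascent and descent.
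\item In \S\ref{secpdiv} and \S\ref{seccube}, we state the results we need on $p$-divisible groups, tempered cohomology, and $p$-adic Hodge theory, and we decompose $\M$ by height.
\item In \S\ref{seccontr} and \S\ref{secdata}, we construct the contraction map and define \emph{K3 data} over $\E_\infty$-rings.
\item In \S\ref{secfamily}, we attach K3 data to a family of K3 surfaces.
\item In \S\ref{secversal} and \S\ref{secrep}, we prove a Serre--Tate type statement and deduce that the spectral lifts of these data are representable.
\item In \S\ref{secglue}, we glue, and prove Ths.\,\ref{thA}--\ref{thC}.
\end{itemize}

\subsection*{Notation}

The prime $p$ is always odd. A \emph{$p$-adic ring} is a $p$-complete and $p$-torsion-free commutative ring. A map of such rings is called \emph{flat}, \emph{faithfully flat}, or \emph{relatively perfect} if its reduction modulo $p$ is; the last term means that the relative Frobenius is an isomorphism. We write $k=\overline{\F}_p$ and $\Witt$ for its ring of Witt vectors, except that $k$ denotes a $p$-adic unit when we discuss Adams operations.

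Objects over an $\E_\infty$-ring $B$ are printed in bold, and $(-)^\heartsuit$ denotes the underlying object over $\pi_0B$. A \emph{lift} of an object $Z$ is a spectral object together with an isomorphism of its underlying object with $Z$. For a $p$-divisible group $G$, we write $T_pG$ both for the flat affine group scheme $\lim G[p^n]$ and for the local system it defines on the generic fibre.

\section{Definitions and background}

\subsection{Realisations of $p$-adic rings}\label{secreal}

Let $\CC$ be the $\infty$-category of $p$-complete, even, weakly periodic $\E_\infty$-rings $B$ such that $\pi_0B$ is torsion-free.\footnote{To form categories of sheaves, we tacitly bound all cardinalities by a sufficiently large cardinal.} A map in $\CC$ is (faithfully) flat if it is so on $\pi_0$. The K\"unneth spectral sequence modulo $p$ shows that $p$-completed pushouts along flat maps stay in $\CC$ and have the expected $\pi_0$. A \emph{sheaf} is a functor from $\CC$ to spaces which satisfies faithfully flat descent. A \emph{flat $B$-scheme} is the functor corepresented by a flat $B$-algebra in $\CC$. Flat schemes, torsors under flat group schemes, and oriented $p$-divisible groups all satisfy descent. For a $p$-adic ring $A$, write $h_A$ for the sheaf $B\mapsto\Hom(A,\pi_0B)$.

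\begin{mydef}
A sheaf $F$ with a map to $h_A$ \emph{realises $A$} if it is corepresented by some $E\in\CC$ and the resulting map $A\to\pi_0E$ is an isomorphism.
\end{mydef}

\begin{prop}\label{updown}
Let $F$ be a sheaf over $h_A$, and let $A\to A'$ be a flat map of $p$-adic rings.
\begin{enumerate}
\item If $A\to A'$ is relatively perfect and $F$ realises $A$, then $F\times_{h_A}h_{A'}$ realises $A'$.
\item Suppose $A\to A'$ is faithfully flat, and let $F'\to F$ be a map of sheaves covering $h_{A'}\to h_A$. Suppose the pullback of $F'$ along any point of $F(B)$ is corepresented by a $B$-algebra $B'\in\CC$ with $\pi_0B\mathbin{\widehat{\otimes}}_AA'\xrightarrow{\simeq}\pi_0B'$. If $F'$ realises $A'$, then $F$ realises $A$.
\item If $A\to A'$ is faithfully flat and relatively perfect, then the converse of part 1 holds.
\end{enumerate}
\end{prop}

\begin{proof}
Let $B\in\CC$, and let $\pi_0B\to C_0$ be a flat, relatively perfect map of $p$-adic rings. Its algebraic cotangent complex vanishes modulo $p$ \cite[Lm.6.5.13]{GR03}, hence so does its $\E_\infty$-cotangent complex \cite[\S25.3.5]{SAG}. All obstruction groups with $p$-complete coefficients therefore vanish. As for \'etale algebras, it follows that $C_0$ lifts uniquely along the Postnikov tower of $\tau_{\geq0}B$, and that maps out of this lift are determined on $\pi_0$; compare \cite[\S5.2]{Lur18}. After base change to $B$, we obtain a $B$-algebra $C\in\CC$ with $\pi_0C=C_0$ and
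\begin{equation}\label{etalelift}
\Map_B(C,B')\simeq\Hom_{\pi_0B}(C_0,\pi_0B')\qquad\text{for all $B$-algebras }B'\in\CC.
\end{equation}
This proves part 1, and reduces part 3 to part 2.

For part 2, the \v{C}ech nerve of $F'\to F$ is corepresented by a cosimplicial object $E^\bullet$ of $\CC$, and $\pi_0E^\bullet$ is the completed Amitsur complex of $A\to A'$. By weak periodicity, each $\pi_{2t}E^\bullet$ is a descent datum for an invertible module. The Bousfield--Kan spectral sequence for $E=\mathrm{Tot}\,E^\bullet$ is thus concentrated on its zero line, so $E\in\CC$ and $\pi_0E=A$. Checking on $\pi_0$, we see that $E^\bullet$ is also the \v{C}ech nerve of the faithfully flat map $E\to E^0$. Hence $F$ and $\Map(E,-)$ are colimits of the same simplicial sheaf.
\end{proof}

For a one-dimensional $p$-divisible group $G$ over a $p$-adic ring $A$, let $\Lift(A,G)$ be the sheaf which sends $B$ to the space of pairs consisting of a map $f\colon A\to\pi_0B$ and an oriented lift of $f^\ast G$. We need the following case of Lurie's theorem. Note that only the $p$-adic topology is used.

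\begin{theorem}[Lurie]\label{lurie}
Let $G$ be the universal deformation, over $A_h=\Z_p[\![u_1,\ldots,u_{h-1}]\!]$, of a connected one-dimensional $p$-divisible group of height $h$ over $\F_p$. Then $\Lift(A_h,G)$ realises $A_h$.
\end{theorem}

\begin{proof}
The Kodaira--Spencer map of $G$ is an isomorphism at the closed point, hence everywhere. So $G$ is nonstationary over the $F$-finite Noetherian ring $A_h/p$. As this ring has a $p$-basis, Grothendieck--Messing theory also shows that $A_h$, with its $p$-adic topology, is the classical deformation ring of $G_{A_h/p}$. By \cite[Th.3.4.1]{Lur18}, the oriented deformation ring of $G_{A_h/p}$ has the required universal property. By \cite[Th.6.0.3]{Lur18}, it is even and weakly periodic with $\pi_0=A_h$.
\end{proof}

\subsection{$p$-divisible groups and their exterior squares}\label{secpdiv}

\begin{lemma}[Tate, Raynaud]\label{tate}
Let $A$ be a Noetherian $p$-adic ring with $A/p$ regular. The functor $T_p$ from $p$-divisible groups over $A$ to local systems on $A[\frac1p]$ is fully faithful. A homomorphism which is injective on $T_p/p$ is a closed immersion, and a sequence which is short exact on $T_p$ is short exact.
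\end{lemma}

\begin{proof}
The ring $A$ is regular, so the first claim is \cite[Th.4]{Tat67}. The others can be checked on closed fibres. Each local ring of $A$ at a closed point has a quotient which is a discrete valuation ring with uniformiser $p$. Over this quotient we apply \cite[Cor.3.3.6]{Ray74}, using $1<p-1$.
\end{proof}

\begin{recall}
A one-dimensional $p$-divisible group $\Psi$ over a $p$-adic ring has an \emph{exterior square} $\Lambda^2\Psi$ \cite[\S3.5]{HL13}. This is a $p$-divisible group whose $p^n$-torsion is Cartier dual to the scheme of alternating pairings $\Psi[p^n]\times\Psi[p^n]\to\mathbf{G}_m$. It therefore receives the universal alternating map from $\Psi[p^n]\times \Psi[p^n]$ to a finite flat group scheme. Its formation commutes with base change, and $T_p\Lambda^2\Psi=\Lambda^2T_p\Psi$ on the generic fibre.
\end{recall}

\begin{recall}\label{tempered}
An oriented $p$-divisible group $\bPsi$ over an $\E_\infty$-ring $B$ defines a functor $BH\mapsto\bPsi(BH)=\Hom(\widehat{H},\bPsi)$ on classifying spaces of finite abelian groups and unpointed maps \cite[Th.3.5.5]{Lur19}. Here $\widehat{H}$ is the Pontryagin dual. We write $X\mapsto\bPsi(X)$ for the left Kan extension of this functor to $\pi$-finite spaces, with values in affine $B$-schemes. The ring of functions on $\bPsi(X)$ is the \emph{tempered cohomology} of $X$. We use three theorems of Lurie.
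\begin{enumerate}
\item The functor $\bPsi(-)$ commutes with base change in $B$ and preserves finite products \cite[\S4.7]{Lur19}.
\item The scheme $\bPsi(K(\Z/p^n,2))$ is finite and flat over $B$, and the cup product identifies its underlying group scheme with $(\Lambda^2\bPsi^\heartsuit)[p^n]$ \cite[Th.4.4.16]{Lur19}.
\item If $B$ is rational and $\bPsi$ is constant with Pontryagin dual $P$, then $\bPsi(X)$ is the constant scheme on the finite set $\colim_m[B(P/p^m),X]$ \cite[\S4.1]{Lur19}.
\end{enumerate}
By part 1 and \'etale descent, $\bPsi(X)$ is also defined when $X$ is a locally constant sheaf of $\pi$-finite spaces on the \'etale site of $B$.
\end{recall}

\subsection{K3 surfaces and the height cube}\label{seccube}

The stack $\M$ is a separated Deligne--Mumford stack of finite type \cite{Riz06}. It is smooth of relative dimension $19$ over $\Z_{(p)}$, as smoothness can only fail at supersingular points \cite[\S2]{Ogu79}. Call an \'etale map $\Spec R\to\M$ \emph{small} if $\omega$ is trivial over $R$ and $\Spec R$ admits an \'etale map to $\mathbf{G}_m^{19}$. Small affines cover $\M$, and anything affine and \'etale over a small affine is small. It therefore suffices to construct sheaves on small affines.

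Fix a small $R$, with K3 surface $\pi\colon X\to\Spec R$ and formal Brauer group $\Br$. Let $I_h=(p,v_1,\ldots,v_{h-1})$ be the ideal of the locus where $\Br$ has height at least $h$, so that $I_{11}=R$. For a Noetherian $R$-algebra $A$ put $L_hA=A[v_h^{-1}]^\wedge_{I_h}$, which is independent of the choice of $v_h$. For a subset $S=\{h_1<\cdots<h_j\}$ of $\{1,\ldots,10\}$ put
\[R_S=L_{h_1}\cdots L_{h_j}R,\qquad\qquad R_h=R_{\{h\}}.\]
These rings form a cube, functorially in $R$. For nonempty $S$, the ring $R_S$ is Noetherian and $p$-adic, and $R_S/p$ is regular with a $p$-basis given by the \'etale coordinates of $R$. The maps between these rings are flat and relatively perfect.

\begin{lemma}\label{cube}
The homotopy limit of the $R_S$ over all nonempty $S$ is $R^\wedge_p$.
\end{lemma}

\begin{proof}
Extend $L_h$ to the derived category of $R$ using derived completion, and let $N_h$ be the fibre of $\mathrm{id}\to L_h$. The total fibre of the cube is $N_1\cdots N_{10}R$. Write $K_h$ for the Koszul complex on $p,v_1,\ldots,v_{h-1}$. If $Z\otimes K_{h+1}=0$, then $v_h$ acts invertibly on $Z\otimes K_h$, so $N_hZ\otimes K_h=0$. Since $K_{11}=0$, descending induction shows that the total fibre vanishes modulo $p$. The limit is $p$-complete, so the claim follows.
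\end{proof}

Write $V=R^2\pi_\ast\Z_p(1)$ for the local system of rank $22$ on $R[\frac1p]$, and for its pullbacks. It has a perfect symmetric form $\langle-,-\rangle$. The class $\xi$ of the polarisation is a section of $V$ which is nowhere divisible by $p$.

\begin{recall}\label{hodge}
We give $\Z_p(1)$ Hodge--Tate weight $1$ and Frobenius slope $-1$.
\begin{enumerate}
\item Crystalline local systems on $R_h[\frac1p]$ are closed under subquotients, duals, and tensor products. The passage to filtered $F$-isocrystals is an exact tensor functor \cite[\S8]{Bri08}.
\item The local system $V$ is crystalline, with filtered $F$-isocrystal $H^2_{\mathrm{dR}}(X)(1)[\frac1p]$ \cite{Fal89,GR24}. Its weights are $1,0,-1$, with multiplicities $1,20,1$. The Tate module of a $p$-divisible group $G$ is crystalline and corresponds to the covariant Dieudonn\'e crystal $\DD(G)$, where $\gr^{-1}\DD(G)=\Lie G$ \cite{Kim15}.
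\item At a $\Witt$-point, the lattices $H^2_{\mathrm{dR}}(X)(1)$ and $\DD(G)$ are the values on $V$ and $T_pG$ of a single tensor functor, the crystalline specialisation of the Breuil--Kisin module \cite[Ths.1.2.1 \& 1.4.2]{Kis10}, \cite[Th.14.6]{BMS18}. In particular, maps $T_pG\to V$ and $T_pG\otimes V\to V$ induce maps between these lattices.
\end{enumerate}
\end{recall}

\begin{theorem}[Liu--Moon]\label{liumoon}
A crystalline $\Z_p$-local system on $R_h[\frac1p]$ with weights in $\{0,1\}$ is the Tate module of a $p$-divisible group over $R_h$, whose dimension is the multiplicity of the weight $1$.
\end{theorem}

\begin{proof}
By \cite[Th.1.2]{LM20}, this holds over the completed local rings of $R_h$ at its closed points and at the generic points of its special fibre; these are power series rings over Cohen rings. The generic points provide an extension of each finite level across codimension one. Take the reflexive hull over $R_h$ of its algebra of functions. By Tate's theorem, the completion of this hull at a closed point agrees in codimension one with the finite flat model there, hence agrees with it everywhere. So the hulls are finite flat and form a $p$-divisible group.
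\end{proof}

\section{K3 data and their spectral lifts}

\subsection{Contraction on exterior squares}\label{seccontr}

Let $\Psi$ be a one-dimensional $p$-divisible group and $Q$ a $\Z_p$-local system, both over a $p$-adic ring. A \emph{pairing} of $Q$ with $\Psi$ is a homomorphism $\Psi\to\Hom(Q,\Q_p/\Z_p)$. By the universal property of $\Lambda^2\Psi$, a pairing defines a \emph{contraction}
\[\iota\colon T_p\Lambda^2\Psi\to\Hom(Q,T_p\Psi),\qquad \iota(x\wedge y)(q)=\langle q,y\rangle x-\langle q,x\rangle y.\]
The target of a pairing is \'etale, so a pairing extends uniquely to any spectral lift of $\Psi$.

\begin{prop}\label{contraction}
Let $\bPsi$ be an oriented $p$-divisible group over $B\in\CC$, with a pairing with $Q$. Then $T_p\Lambda^2\bPsi=\lim_n\bPsi(K(\Z/p^n,2))$ is a flat commutative group scheme lifting $T_p\Lambda^2\bPsi^\heartsuit$, and $\iota$ lifts to a homomorphism
\[\boldsymbol{\iota}\colon T_p\Lambda^2\bPsi\to\Hom(Q,T_p\bPsi).\]
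This lift is natural in $B$, covariantly natural in $\bPsi$, and contravariantly natural in $Q$, for maps which respect the pairings.
\end{prop}

\begin{proof}
The first claim follows from Rcl.\,\ref{tempered}. Let $X$ range over the spaces $K(H,1)$ and $K(H,2)$ with $H$ finite abelian, and consider the \'etale sheaf of spaces
\[\LL X=\colim_m\Map(B(Q/p^m),X).\]
Evaluation at the base point gives an equivalence $\LL BH\simeq BH\times\Hom(Q,H)$, which is natural for unpointed maps of $BH$. The sheaf $\LL K(H,2)$ underlies a complex of sheaves of abelian groups, with homotopy sheaves
\begin{equation}\label{threegroups}
\pi_2=H,\qquad \pi_1=\Hom(Q,H),\qquad \pi_0=\Hom(\Lambda^2Q,H).
\end{equation}
In both cases $\LL X$ is locally constant and $\pi$-finite, so $\bPsi(\LL X)$ is defined.

The pairing gives a map from $\bPsi(BH)=\Hom(\widehat{H},\bPsi)$ to the finite \'etale scheme $\Hom(Q,H)$. Its graph is a natural map $\bPsi(BH)\to\bPsi(\LL BH)$. As $\bPsi(-)$ is a left Kan extension, this extends in an essentially unique way to a natural transformation $\bPsi(X)\to\bPsi(\LL X)$.

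Now let $H$ be a $p$-group. The group $\{\pm1\}$ acts naturally on $Q$, hence on $\LL K(H,2)$, and $-1$ acts on the three sheaves (\ref{threegroups}) by $+1$, $-1$, and $+1$. Since $2$ is invertible, the sign eigenspace is a natural summand, and this summand is $K(\Hom(Q,H),1)$. We obtain maps
\[\bPsi(K(H,2))\to\bPsi(\LL K(H,2))\to\bPsi(K(\Hom(Q,H),1)).\]
These are transformations of product-preserving functors of $H$, so they are homomorphisms of abelian group objects. For $H=\Z/p^n$ the last term is $\Hom(Q,\bPsi[p^n])$, and we define $\boldsymbol{\iota}$ by passing to the limit. Each step has the stated naturality.

It remains to identify $\boldsymbol{\iota}^\heartsuit$. As $\pi_0B$ is torsion-free, we may invert $p$ and then assume that $\bPsi$ and $Q$ are constant. Let $P$ be dual to $T_p\bPsi$, so that the pairing is a map $e\colon Q\to P$. Under Rcl.\,\ref{tempered}(3), the map $\bPsi(X)\to\bPsi(\LL X)$ is pullback along $\mathrm{id}+e\colon P\times Q\to P$. Indeed, this holds for $X=BH$, and every point of $\bPsi(X)$ comes from some $\bPsi(BH)$. A class in $H^2(P;H)$ is an alternating form $u$, and the mixed K\"unneth component of its pullback is $(q,z)\mapsto\pm u(z,e(q))$, with a universal sign. This is $\pm\iota$, and we change the sign of $\boldsymbol{\iota}$ if necessary.
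\end{proof}

We also allow pairings with values in $\lambda\otimes\Q_p/\Z_p$, for a free $\Z_p$-module $\lambda$ of rank one. Running the construction with $Q\otimes\lambda^\vee$ and $H=\lambda^\vee/p^n$ gives a map $T_p\Lambda^2\bPsi\otimes\lambda^\vee\to\Hom(Q,T_p\bPsi)$, which is natural for isomorphisms of $\lambda$ too.

\subsection{Frames and K3 data}\label{secdata}

\begin{mydef}
A \emph{frame} over $B\in\CC$ consists of
\begin{itemize}
\item a chain $\bG\subseteq\bPsi'\subseteq\bPsi$ of oriented $p$-divisible groups with \'etale quotients;
\item free $\Z_p$-modules $\lambda$ and $\nu$ of rank one;\footnote{These only serve to make room for the Adams operations. Until \S\ref{secglue}, both can be read as $\Z_p$.}
\item a $\lambda$-valued pairing of $Q=T_p(\bPsi/\bG)$ with $\bPsi'$.
\end{itemize}
A morphism from a first frame to a second is an oriented inclusion $\bPsi_2\subseteq\bPsi_1$ with \'etale quotient, together with isomorphisms of the modules $\lambda$ and $\nu$, such that
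\[\bG_2\subseteq\bG_1\subseteq\bPsi_1'\subseteq\bPsi_2'\subseteq\bPsi_2\subseteq\bPsi_1\]
and the two induced pairings of $Q_2$ with $\bPsi_1'$ agree. Write $\Fr(B)$ for the $\infty$-category of frames.
\end{mydef}

To a frame we attach the sheaves on $B$-algebras
\[\bU=T_p\Lambda^2\bPsi'\otimes\lambda^\vee,\qquad\qquad \bY=\Map_{\bG/}(\bPsi,\bPsi').\]
Thus $\bY$ classifies homomorphisms $\bPsi\to\bPsi'$ which extend the inclusion of $\bG$. It has sections flat-locally, as $\bPsi\to\bPsi/\bG$ splits flat-locally. Hence $\bY$ is a torsor under $\Map(\bPsi/\bG,\bPsi')=\Hom(Q,T_p\bPsi')$, and in particular it is a flat $B$-scheme. The group $\bU$ acts on $\bY$ through $\boldsymbol{\iota}$. A morphism of frames induces maps $\bU_1\to\bU_2$ and $\bY_1\to\bY_2$, the latter by composing with the inclusions. By Pr.\,\ref{contraction}, the action of $\bU$ on $\bY$ is a functor of the frame.

\begin{mydef}
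A \emph{K3 datum} over $B$ is a frame together with a homomorphism $\bxi\colon\nu\otimes\Q_p/\Z_p\to\bPsi'$, a $\bU$-torsor $\btau$, and an equivariant map $\br\colon\btau\to\bY$. The pair $(\btau,\br)$ is a point of the quotient stack $\bY/\bU$, so this extra structure pushes forward along morphisms of frames. Write $\Dat(B)\to\Fr(B)$ for the resulting left fibration.
\end{mydef}

The same definitions, with one-dimensional $p$-divisible groups and the algebraic contraction $\iota$, give ordinary categories $\Fr(A)$ and $\Dat(A)$ for a $p$-adic ring $A$. By Pr.\,\ref{contraction}, taking underlying objects defines a functor $\Dat(B)\to\Dat(\pi_0B)$, natural in $B$.

\begin{prop}\label{leftfib}
The functor $\Dat(B)\to\Dat(\pi_0B)$ is a left fibration, up to equivalence.
\end{prop}

\begin{proof}
A subgroup of $\bPsi^\heartsuit$ with \'etale quotient is open and closed. It therefore lifts uniquely to a subgroup of $\bPsi$, which inherits the orientation. Pairings also lift uniquely. The frames under a given frame thus form the same category in $\Fr(B)$ as in $\Fr(\pi_0B)$, which says that $\Fr(B)\to\Fr(\pi_0B)$ is a left fibration. Our functor is then a map between left fibrations over $\Fr(\pi_0B)$, so it is one itself.
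\end{proof}

For $D\in\Dat(A)$, let $\Lift(A,D)$ be the functor which sends $B$ to the space of pairs consisting of a map $f\colon A\to\pi_0B$ and a lift of $f^\ast D$ to $\Dat(B)$. This is a sheaf over $h_A$, since each ingredient of a lift satisfies descent. By Pr.\,\ref{leftfib}, it is a functor of the pair $(A,D)$, where a morphism $(A_1,D_1)\to(A_2,D_2)$ is a ring map $f\colon A_2\to A_1$ together with a morphism $D_1\to f^\ast D_2$. These pairs form an ordinary category. Any commutative diagram of pairs therefore gives a fully coherent diagram of sheaves.

\subsection{The K3 data of a family of K3 surfaces}\label{secfamily}

Fix a small $R$. Over $R_h$, Weierstrass preparation shows that $G_h=\Br[p^\infty]$ is a one-dimensional $p$-divisible group of height $h$. Put $W_h=T_pG_h$. For $h<h'$, the pullback of $G_h$ to $R_{\{h,h'\}}$ is the connected part of the pullback of $G_{h'}$ with respect to the $I_h$-adic topology. This gives an inclusion $G_h\subseteq G_{h'}$ which is the identity on $\Br$.

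\begin{prop}\label{kummer}
There is a natural embedding $W_h\subseteq V$ over $R_h[\frac1p]$, whose image is isotropic and is a direct summand on stalks. These embeddings are compatible with the inclusions $G_h\subseteq G_{h'}$.
\end{prop}

\begin{proof}
We carry out the construction of \cite[\S IV]{AM77} in families. The fppf sheaf $\Phi_n=R^2\pi_\ast\mu_{p^n}$ is an algebraic space of finite presentation over $R$ \cite[Th.1.2]{Bra23}. Let $J$ be a nilpotent ideal in an $R$-algebra $A$. The sheaf $1+J\OO_{X_A}$ has cohomology groups $1+J$, $0$, and $\Br(J)$ in degrees $0$, $1$, and $2$. As $\pi_\ast\mu_{p^n}=\mu_{p^n}$ and $R^1\pi_\ast\mu_{p^n}=0$, the Kummer sequence for the pair $(X_A,X_{A/J})$ gives a natural isomorphism
\begin{equation}\label{infinitesimal}
\Br(J)[p^n]\simeq\ker\big(\Phi_n(A)\to\Phi_n(A/J)\big).
\end{equation}
Modulo $I_h^m$, the augmentation ideal of $G_h[p^n]$ is nilpotent. Moreover, $\Phi_n(A)=\lim\Phi_n(A/I_h^m)$ whenever $A$ is $I_h$-adically complete \cite[Th.1.1]{Bha16}. There is thus a unique homomorphism $G_h[p^n]\to\Phi_n$ which agrees with (\ref{infinitesimal}) on infinitesimal neighbourhoods of the zero section. The same uniqueness holds over $R_{\{h,h'\}}$, which gives the compatibility. Inverting $p$ and letting $n$ vary, we obtain $W_h\to V$.

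The remaining claims can be checked at one $\Witt$-point of each component of $R_h$. Let $K$ be a finite extension of $\Witt[\frac1p]$. By (\ref{infinitesimal}), applied to the Artinian quotients of $\OO_K$, the group $G_h[p^n](\OO_K)$ injects into $\Phi_n(\OO_K)=H^2(X_{\OO_K},\mu_{p^n})$. This in turn injects into $H^2(X_K,\mu_{p^n})$, because restriction from the smooth model $X_{\OO_K}$ to $X_K$ is bijective on Picard groups and injective on Brauer groups. Letting $K$ grow shows that $W_h/p^n\to V/p^n$ is injective. Finally, the form gives a map $W_h\to W_h^\vee$ between crystalline representations of slopes $-1/h$ and $1/h$, and such a map is zero.
\end{proof}

The local system $W_h$ contains the weight $1$ of $V$, and $V/W_h^\perp=W_h^\vee$ contains the weight $-1$. Hence $W_h^\perp$ has weights in $\{0,1\}$, and the unimodular local system $M_h=W_h^\perp/W_h$, of rank $22-2h$, has weight $0$. By Th.\,\ref{liumoon} and Lm.\,\ref{tate}, we have $W_h^\perp=T_p\Psi_h$ for a one-dimensional $p$-divisible group $\Psi_h\supseteq G_h$ with \'etale quotient.

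The group $G_h$ is connected at closed points, so it has no nonzero map to $\Q_p/\Z_p$. Therefore $\xi\in W_h^\perp$. By Lm.\,\ref{tate}, $\xi$ defines a closed immersion $\Q_p/\Z_p\to\Psi_h$, which meets $G_h$ trivially at closed points. It follows that the image $\bar\xi\in M_h$ is nowhere divisible by $p$.

Identify $\Lambda^2V$ with the Lie algebra $\so(V)$ by sending $x\wedge y$ to $2\langle-,y\rangle x-2\langle-,x\rangle y$. Then $\Lambda^2W_h^\perp$ consists of the elements which kill $W_h$. Define
\begin{align*}
\fg_h&=\{x\in\so(V)\mid x\text{ acts on }W_h\text{ by a scalar }c(x)\},\\
\fg_h'&=\{x\in\fg_h\mid x\text{ acts on }M_h\text{ by zero}\},\\
\fg_h^\circ&=\{x\in\fg_h'\mid x\xi=0\},\qquad\qquad \fu_h^\circ=\ker(c\colon\fg_h^\circ\to\Z_p).
\end{align*}
On a stalk, choose a complement $\widetilde{M}$ to $W_h$ in $W_h^\perp$ which contains $\xi$, and an isotropic complement $W^-$ to $W_h$ in $\widetilde{M}^\perp$. The endomorphism $(1,0,-1)$ of $W_h\oplus\widetilde{M}\oplus W^-$ lies in $\fg_h^\circ$. Together with the primitivity of $\bar\xi$, this shows that the following sequences are exact:
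\begin{equation}\label{sequences}
\begin{gathered}
0\to\Lambda^2W_h^\perp\to\fg_h\xrightarrow{c}\Z_p\to0,\qquad\quad 0\to\fg_h'\to\fg_h\to\so(M_h)\to0,\\
0\to\fu_h^\circ\to\fg_h^\circ\xrightarrow{c}\Z_p\to0,\qquad\quad 0\to\fu_h^\circ\to\fg_h'\xrightarrow{x\mapsto(c(x),\,x\xi)}\Z_p\oplus W_h\to0.
\end{gathered}
\end{equation}
All terms are crystalline with weights in $\{0,1\}$. These sequences therefore come from exact sequences of $p$-divisible groups over $R_h$, and we use the same symbols for the flat group schemes over $R_h$ given by their Tate modules. The local system $\fu_h^\circ$ is an extension of $W_h\otimes\bar\xi^\perp$ by $\Lambda^2W_h$, so its $p$-divisible group has dimension
\begin{equation}\label{dimension}
(21-2h)+(h-1)=20-h.
\end{equation}
Let $\tau_h\supseteq\tau_h'\supseteq\tau_h^\circ$ be the fibres of $\fg_h\supseteq\fg_h'\supseteq\fg_h^\circ$ over $c=1$. These are faithfully flat affine $R_h$-schemes. The first is a torsor under $T_p\Lambda^2\Psi_h$, and the last is a torsor under $\fu_h^\circ$.

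\begin{construction}\label{datum}
Let $S$ be nonempty, with minimum $a$ and maximum $b$. Over $R_S$, Pr.\,\ref{kummer} and Lm.\,\ref{tate} give inclusions with \'etale quotients
\[G_a\subseteq G_b\subseteq\Psi_b\subseteq\Psi_a.\]
We define a K3 datum $D_S$ over $R_S$. Its frame is $G_b\subseteq\Psi_b\subseteq\Psi_a$, with $\lambda=\nu=\Z_p$, and with the pairing of $Q=W_a^\perp/W_b$ with $\Psi_b$ induced by the form on $V$. The homomorphism $\Q_p/\Z_p\to\Psi_b$ is $\xi$, and the torsor is $\tau_b$. A point $\delta$ of $\tau_b$ acts by $1$ on $W_b$ and by $-1$ on $V/W_b^\perp$, so we may set
\[r_\delta=\tfrac12(1+\delta)\colon W_a^\perp\to W_b^\perp.\]
This formula defines a map $r\colon\tau_b\to Y$ over $R_S$, and not just on the generic fibre. Indeed, $x\mapsto\frac12(c(x)-x)$ is a homomorphism $\fg_b\to\Hom(Q,T_p\Psi_a)$, which extends over $R_S$ by Lm.\,\ref{tate}. Subtracting its value at $\delta$ from the identity gives an endomorphism $r_\delta$ of $\Psi_a$. This endomorphism fixes $G_b$, lands in $\Psi_b$, and satisfies $r_{\delta+u}=r_\delta+\iota(u)$, since by flatness these statements can be checked on the generic fibre.

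If $S'\subseteq S$ has minimum $a'$ and maximum $b'$, then the inclusions $\Psi_{a'}\subseteq\Psi_a$ and $\tau_b\subseteq\tau_{b'}$ define a morphism $(R_S,D_S)\to(R_{S'},D_{S'})$. These morphisms are compatible with composition and with maps of small affines, as they are induced by inclusions of subobjects of $V$ and $\so(V)$.
\end{construction}

\section{Construction of the sheaf}

We will show that $\Lift(R_S,D_S)$ realises $R_S$ by passing to the cover $\tau_b^\circ$. Over this cover the datum $D_S$ splits, and only the $p$-divisible group $G_b$ remains to be lifted.

\subsection{A Serre--Tate theorem}\label{secversal}

Fix $h$, and drop it from the notation for $G$, $\Psi$, $\fg^\circ$, $\fu^\circ$, $\tau^\circ$, and $I$. Write $0\to N\to\Gamma\to\Q_p/\Z_p\to0$ for the sequence of $p$-divisible groups over $R_h$ with $T_pN=\fu^\circ$ and $T_p\Gamma=\fg^\circ$.

\begin{prop}\label{tangent}
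Let $t\colon R_h\to k[\epsilon]/\epsilon^2$ be a tangent vector. If $t^\ast G$ and $t^\ast\Gamma$ are constant deformations, then $t=0$.
\end{prop}

\begin{proof}
Lift $t$ to a tangent vector at a $\Witt$-point $y$, and evaluate all crystals at $y$. Put $H=H^2_{\mathrm{dR}}(X_y)(1)$, so that $\Fil^1H$ is an isotropic line $\ell$ and $\Fil^0H=\ell^\perp$. For each filtered $F$-isocrystal, the connection along the lifted vector induces maps $\theta\colon\gr^i\to\gr^{i-1}$, which are compatible with morphisms and tensor products. On $H$, $\DD(G)$, and $\DD(\Gamma)$ these maps are integral, and modulo $p$ they are the Kodaira--Spencer maps of $t$. By assumption, $\theta\equiv0$ modulo $p$ on $\DD(G)$ and $\DD(\Gamma)$. For a K3 surface over $k$, the map $H^1(T)\to\Hom(H^0(\Omega^2),H^1(\Omega^1))$ is an isomorphism. It therefore suffices to show that $\theta\colon\ell\to\ell^\perp/\ell$ vanishes modulo $p$.

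Let $H_+$ be the saturation of $\DD(G)$ in $H$. We claim that $H_+=p^{-i}\DD(G)$ for some $i$. We have $\varphi(\Fil^0H_++pH_+)\subseteq H_+$, since the same holds for $H$. Equality holds, as $\Fil^0H_++pH_+$ has colength $1$ in $H_+$ and the determinant of $\varphi$ on $H_+$ has valuation $-1$. By Dieudonn\'e and Grothendieck--Messing theory, $H_+$ is then the filtered Dieudonn\'e module of a $p$-divisible group over $\Witt$ isogenous to $G_y$. The series $[p](x)/x$ of $G_y$ is a unit times an Eisenstein polynomial, so $T_pG_y/p$ is irreducible. All Galois-stable lattices in $T_pG_y[\frac1p]$ are thus homothetic, and the claim follows from Tate's theorem. In particular,
\begin{equation}\label{thetaplus}
\theta(H_+\cap\ell^\perp)\subseteq p\cdot\gr^{-1}H.
\end{equation}

By Rcl.\,\ref{hodge}, the inclusion $\fg^\circ\subseteq\so(V)$ induces an integral filtered map $\DD(\Gamma)\to\so(H)$. Choose an element of $\Fil^0\DD(\Gamma)$ over $1\in\DD(\Q_p/\Z_p)$, and let $\delta\in\so(H)$ be its image. Then $\delta$ preserves $\ell$, and it acts by $1$, $0$, and $-1$ on $H_+$, $H_+^\perp/H_+$, and $H/H_+^\perp$. As $p$ is odd, there is an eigenspace decomposition $H=H_+\oplus H_0\oplus H_-$, in which $H_-$ is isotropic and dual to $H_+$. Since $\gr^{-1}H_+\neq0$, the line $\ell$ is not orthogonal to $H_+$. Being an eigenline of $\delta$, it lies in $H_-$.

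Now $\theta\equiv0$ on $\DD(\Gamma)$, so $[\theta,\delta]\equiv0$ on $\gr H$. Modulo $p$, the image $\theta(\ell)$ therefore lies in the $(-1)$-eigenspace $H_-/\ell$ of $\ell^\perp/\ell$. As $\theta$ is skew-adjoint, (\ref{thetaplus}) shows that $\theta(\ell)$ is orthogonal to $H_+\cap\ell^\perp$ modulo $p$. The pairing between $H_-/\ell$ and $H_+\cap\ell^\perp$ is perfect, so $\theta(\ell)\equiv0$.
\end{proof}

Write $\tau^\circ=\lim\tau^\circ(n)$, where $\tau^\circ(n)$ is the fibre of $\Gamma[p^n]\to\Z/p^n$ over $1$. This is a torsor under $N[p^n]$. The next statement is an analogue of the perfectness of Igusa varieties \cite[\S4.3]{CS17}.

\begin{prop}\label{perfect}
The sequence $p,v_1,\ldots,v_{h-1}$ is regular in $R_h$, and the ring $\OO(\tau^\circ)/I$ is perfect.
\end{prop}

\begin{proof}
Let $Z=\Spec R_h/I$, which is of finite type over $\F_p$, and let $Z_n$ be the restriction of $\tau^\circ(n)$ to $Z$. We first show that $Z_1\to Z$ is zero on tangent spaces at $k$-points.

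Let $t$ be a tangent vector of $Z$ which lifts to $Z_1$. By Lubin--Tate theory, $t^\ast G$ is constant. The torsor $t^\ast\tau^\circ(1)$ is trivial, so the class of $t^\ast\Gamma$ in $\Ext^1(\Q_p/\Z_p,t^\ast N)$ is divisible by $p$. This group is killed by $p$: every extension splits over $k$, and $p$ times a splitting lifts to $k[\epsilon]/\epsilon^2$ by Drinfeld's rigidity lemma \cite[Lm.1.1.3]{Kat81}. Hence $t^\ast\Gamma$ splits, and $t$ lifts to a point $\delta$ of $\tau^\circ$. Then $1-\delta$ splits the map $t^\ast\Psi\to t^\ast(\Psi/G)$, so $t^\ast\Psi$ is constant. The group $N$ is the common kernel of the projection $\Lambda^2\Psi\to\Lambda^2M_h\otimes\Q_p/\Z_p$ and the contraction $\Lambda^2\Psi\to\Psi$ with $\bar\xi$. So $t^\ast N$ is constant, and therefore so is $t^\ast\Gamma$. By Pr.\,\ref{tangent}, $t=0$.

It follows that for $n\geq1$, each tangent space of $Z_n$ is the tangent space of its fibre over $Z$. This is $\Lie N$, which has dimension $20-h$ by (\ref{dimension}). On the other hand, $Z_n$ is finite and faithfully flat over $Z$, and $Z$ is cut out by $h-1$ equations in a smooth scheme of dimension $19$. Thus $Z_n$ has dimension at least $20-h$ at every point. We conclude that $Z_n$ is smooth and that $Z$ has pure dimension $20-h$. As $R_h$ is regular and $I$ lies in its Jacobson radical, the given sequence is regular.

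On tangent spaces, $Z_{n+1}\to Z_n$ is multiplication by $p$ on $\Lie N$, which is zero. Each function on $Z_n$ therefore has vanishing differential on the smooth scheme $Z_{n+1}$, and so becomes a $p$th power there. The ring $\colim\OO(Z_n)$ is also reduced, hence perfect.
\end{proof}

\subsection{Representability}\label{secrep}

\begin{prop}\label{cover}
The sheaf $\Lift(\OO(\tau_h^\circ)^\wedge_p,G_h)$ realises $\OO(\tau_h^\circ)^\wedge_p$.
\end{prop}

\begin{proof}
We keep the notation of \S\ref{secversal}. By Lazard's theorem, there is a tower of finite \'etale covers of $R_h/I$ over whose limit $G$ becomes isomorphic to a fixed $p$-divisible group defined over $\F_p$. Lift this tower to $R_h$, let $C$ be the tensor product of its colimit with $\OO(\tau^\circ)$, and let $\widehat{C}$ be the $I$-adic completion of $C$.

The ring $C$ is a filtered colimit of finite flat $R_h$-algebras along faithfully flat maps. These algebras are Noetherian and contain $I$ in their Jacobson radicals, so $\widehat{C}$ is faithfully flat over each of them, and hence over $C$. By Pr.\,\ref{perfect}, the ring $\kappa=C/I$ is perfect and
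\[\widehat{C}/p\simeq\kappa[\![v_1,\ldots,v_{h-1}]\!].\]
By Lubin--Tate theory, $G_{\widehat{C}}$ is pulled back along a map $A_h\to\widehat{C}$ which sends $p,u_1,\ldots,u_{h-1}$ to generators of $I$. Modulo $p$ this map is thus $\F_p[\![u_1,\ldots,u_{h-1}]\!]\to\kappa[\![u_1,\ldots,u_{h-1}]\!]$, which is flat and relatively perfect. By Th.\,\ref{lurie} and Pr.\,\ref{updown}(1), the sheaf $\Lift(\widehat{C},G)$ realises $\widehat{C}$.

The map $\OO(\tau^\circ)\to C$ is ind-\'etale and faithfully flat. By Pr.\,\ref{updown}(3), it now suffices to show that $C/p\to\widehat{C}/p$ is relatively perfect. Flat-locally on the base, $\tau^\circ(n+1)\to\tau^\circ(n)$ is multiplication by $p$ on $N[p^{n+1}]$, which modulo $p$ factors through the relative Frobenius. Hence $C/p$ is generated by $R_h/p$ together with its $p$th powers. As $R_h/p$ is $F$-finite, $C/p$ is a finite module over itself via Frobenius. The monomials $v_1^{e_1}\cdots v_{h-1}^{e_{h-1}}$ with $0\leq e_i<p$ generate this module modulo $I$, since $\kappa$ is perfect. By Nakayama's lemma they generate it. They form a basis of the corresponding module for $\widehat{C}/p$, and $C/p\to\widehat{C}/p$ is injective, so they are also linearly independent. The two rings thus have a common $p$-basis, as required.
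\end{proof}

\begin{theorem}\label{represent}
For each small $R$ and each nonempty $S$, the sheaf $\Lift(R_S,D_S)$ realises $R_S$.
\end{theorem}

\begin{proof}
Use the notation of Con.\,\ref{datum}. Put $F=\Lift(R_S,D_S)$, and let $A'$ be the $p$-completion of $\OO(\tau_b^\circ)\otimes_{R_b}R_S$, which is faithfully flat over $R_S$. We will construct a map $F'\to F$ as in Pr.\,\ref{updown}(2), and then identify $F'$.

Consider a point of $F(B)$, given by $f\colon R_S\to\pi_0B$ and a datum $(\bG_b\subseteq\bPsi_b\subseteq\bPsi_a,\bxi,\btau,\br)$. The subscheme $\tau_b'\subseteq\tau_b$ is a fibre of a map to the pro-finite \'etale scheme $\so(M_b)$, so it is an intersection of open and closed subschemes. It therefore lifts uniquely to a flat $B$-scheme $\btau'\subseteq\btau$. Consider the map
\[\btau'\to T_p\bPsi_b,\qquad\qquad \delta\mapsto2\,\br_\delta\circ\bxi-\bxi.\]
Its underlying map is $\delta\mapsto\delta\xi$. It thus factors through $T_p\bG_b$, and $\btau'\to T_p\bG_b$ is faithfully flat by the last sequence in (\ref{sequences}). Its fibre $\btau^\circ$ over the zero section is then a flat $B$-scheme lifting $f^\ast\tau_b^\circ$. Let $F'(B)$ be the space of points of $F(B)$ together with a section of $\btau^\circ$. The underlying section defines a map $F'\to h_{A'}$, and $F'\to F$ satisfies the hypothesis of Pr.\,\ref{updown}(2) by construction.

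We claim that the forgetful map $F'\to\Lift(A',G_b)$ is an equivalence. Fix a point of $h_{A'}(B)$, that is, a map $f$ together with a point $\delta\in\tau_b^\circ(\pi_0B)$. A section of $\btau$ trivialises it, and an equivariant map out of a trivial torsor is the same as a point of its target. The fibre of $F'(B)$ over $(f,\delta)$ is therefore the space of the following data:
\begin{enumerate}
\item an oriented lift $\bPsi_a$ of $f^\ast\Psi_a$, which determines $\bG_b$ and $\bPsi_b$;
\item a point $\br$ of $\Map_{\bG_b/}(\bPsi_a,\bPsi_b)$ lifting $r_\delta$;
\item a lift $\bxi$ of $\xi$, together with a nullhomotopy of $2\,\br\circ\bxi-\bxi$.
\end{enumerate}
Write $\mathrm{pr}\colon\bPsi_a\to\bPsi_a/\bG_b$ for the projection. Its target is \'etale, so this target and all maps into it are determined by their underlying classical objects. Similarly, the condition that a map into $\bPsi_a$ lands in $\bPsi_b$ depends only on its underlying map. Writing $\br=1-\bs\circ\mathrm{pr}$, we see that item 2 is the same as a map $\bs\colon\bPsi_a/\bG_b\to\bPsi_a$ lifting $\frac12(1-\delta)$.

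In these terms, item 3 is a lift $\bxi$ together with a homotopy $\bxi\simeq2\,\bs\circ\mathrm{pr}\circ\bxi$. The right-hand side is $2\,\bs\circ\bar\xi$, which does not depend on $\bxi$, and which lifts $\xi$ because $\delta\xi=0$. So item 3 is a contractible choice.

Finally, the endomorphism $\mathrm{pr}\circ\bs$ of $Q=W_a^\perp/W_b$ acts by $\frac12$ on $M_b$ and by $1$ on $Q/M_b$, so it is invertible. Hence $\bs$ induces an equivalence $\bG_b\oplus(\bPsi_a/\bG_b)\simeq\bPsi_a$. Conversely, an oriented lift $\bG_b$ of $f^\ast G_b$ determines items 1 and 2 by this formula. This proves the claim.

The map $\OO(\tau_b^\circ)^\wedge_p\to A'$ is a base change of $R_b\to R_S$, so it is flat and relatively perfect. By Prs.\,\ref{cover} and \ref{updown}(1), the sheaf $F'$ realises $A'$. By Pr.\,\ref{updown}(2), the sheaf $F$ realises $R_S$.
\end{proof}

\subsection{Gluing and Adams operations (Ths.\,\ref{thA}--\ref{thC})}\label{secglue}

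We first glue along the height cube, which gives a $p$-complete version of the main theorems.

\begin{theorem}\label{padic}
There is a functor $R\mapsto\widehat{E}(R)$ from small affines to $\CC$, with natural isomorphisms $\pi_0\widehat{E}(R)\simeq R^\wedge_p$ and $\Spf\widehat{E}(R)^0(\mathbf{CP}^\infty)\simeq\Br$. The group $\Z_p^\times$ acts on this functor by automorphisms $\psi^k$, which induce multiplication by $k^t$ on $\pi_{2t}$.
\end{theorem}

\begin{proof}
By Con.\,\ref{datum} and Pr.\,\ref{leftfib}, the sheaves $\Lift(R_S,D_S)$ are a functor of the pair $(R,S)$. By Th.\,\ref{represent} and the Yoneda lemma, they are corepresented by a functor $(R,S)\mapsto E_S(R)\in\CC$ with $\pi_0E_S(R)=R_S$. The orientation of the universal $\bPsi_a$ identifies the formal group of $E_S(R)$ with the identity component of $\Psi_a$ \cite[Pr.4.3.23]{Lur18}, which is $\Br$. This identification is natural in $(R,S)$, as the inclusions in Con.\,\ref{datum} are the identity on $\Br$. The cotangent space of $\Br$ is $\omega$, so $\pi_{2t}E_S(R)\simeq\omega^{\otimes t}\otimes_RR_S$ naturally. Define
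\[\widehat{E}(R)=\lim_{S\neq\varnothing}E_S(R).\]
By Lm.\,\ref{cube}, the spectral sequence for this finite limit is concentrated on its zero line. Hence $\widehat{E}(R)$ is even, with $\pi_{2t}=\omega^{\otimes t}\otimes_RR^\wedge_p$. Isomorphisms between its formal group and $\Br$ are classified by an affine scheme over $R^\wedge_p$. We have compatible points of this scheme over the rings $R_S$, and so a point over their limit $R^\wedge_p$.

A unit $k\in\Z_p^\times$ acts on the frame of $D_S$, by $k$ on $\Psi_a$ and $\nu$, and by $k^2$ on $\lambda$. This automorphism commutes with $\xi$ and induces the identity on $U$ and $Y$. Together with the identity of $\tau_b$, it is an automorphism of $D_S$. We obtain an action of $\Z_p^\times$ on the diagram of pairs $(R_S,D_S)$, and hence a coherent action on $\widehat{E}$. This action is trivial on $\pi_0$. After replacing $k$ by $k^{-1}$ if necessary, it induces multiplication by $k$ on $\pi_2=\omega$, and so by $k^t$ on $\pi_{2t}$.
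\end{proof}

\begin{proof}[Proof of Th.\,\ref{thA}]
Let $R$ be small, and consider the action of $\Z$ on $\widehat{E}(R)[\frac1p]$ generated by $\psi^2$. The map $\psi^2-1$ is invertible on $\pi_{2t}$ for $t\neq0$. The connective cover of the homotopy fixed points is therefore the discrete ring $R^\wedge_p[\frac1p]$. This makes $\widehat{E}(R)[\frac1p]$ an $\E_\infty$-algebra over $R[\frac1p]$, naturally in $R$, and $\psi^2$ is linear for this structure.

In the same way, the fibre of $\psi^2-2$ has homotopy groups only in degrees $1$ and $2$. Its $2$-connective cover is $\Sigma^2\omega\otimes_RR^\wedge_p[\frac1p]$. We obtain a natural $R[\frac1p]$-linear map $\Sigma^2\omega[\frac1p]\to\widehat{E}(R)[\frac1p]$ which induces the evident map on $\pi_2$. Let $E_\Q(R)$ be the free $\E_\infty$-algebra over $R[\frac1p]$ on $\Sigma^2\omega[\frac1p]$, localised at the generators of $\pi_2$. It is even with $\pi_{2t}=\omega^{\otimes t}[\frac1p]$, and it maps naturally to $\widehat{E}(R)[\frac1p]$. Define
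\[\Otop(\Spec R)=\widehat{E}(R)\times_{\widehat{E}(R)[\frac1p]}E_\Q(R).\]
The sequence $0\to R\to R^\wedge_p\oplus R[\frac1p]\to R^\wedge_p[\frac1p]\to0$ is exact, so this $\E_\infty$-ring is even and weakly periodic, with $\pi_{2t}=\omega^{\otimes t}$.

Over a $\Q$-algebra, an isomorphism of cotangent spaces comes from a unique isomorphism of one-dimensional formal groups. The isomorphism of Th.\,\ref{padic} over $R^\wedge_p$ thus glues with a unique isomorphism over $R[\frac1p]$. This identifies the formal group of $\Otop(\Spec R)$ with $\Br$, naturally in $R$.

The homotopy presheaves of $\Otop$ are quasi-coherent. The \v{C}ech spectral sequence of an affine \'etale cover therefore collapses, so $\Otop$ is a sheaf on small affines and extends to the \'etale site of $\M$. For an arbitrary affine $\Spec R$ which is \'etale over $\M$, the same spectral sequence for a cover by small affines computes the homotopy groups of $\Otop(\Spec R)$, and the isomorphism of formal groups descends.
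\end{proof}

\begin{proof}[Proof of Th.\,\ref{thB}]
Let $x$ be the geometric point of $\M$ given by $(X,\xi)$. The group $\mathrm{Aut}(X,\xi)$ acts on the category of \'etale neighbourhoods of $x$, hence on the stalk of $\Otop$ at $x$ and on the $p$-completion $B\in\CC$ of this stalk. The map from $\pi_0B$ to the universal deformation ring of $(X,\xi)$ is equivariant and flat. It is relatively perfect, since \'etale coordinates near $x$ give a $p$-basis of both rings modulo $p$. It therefore lifts to a $B$-algebra in $\CC$, whose formal group is the formal Brauer group by base change. This lift is functorial by (\ref{etalelift}), so it inherits the action.
\end{proof}

\begin{proof}[Proof of Th.\,\ref{thC}]
On small affines, the $p$-completion of $\Otop$ is $\widehat{E}$, so this follows from Th.\,\ref{padic}.
\end{proof}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{BMS18}

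\bibitem[AM77]{AM77} M.~Artin and B.~Mazur. Formal groups arising from algebraic varieties. \emph{Ann. Sci. \'Ecole Norm. Sup.} 10, 1977.

\bibitem[Beh14]{Beh14} M.~Behrens. The construction of tmf. In \emph{Topological modular forms}, Math. Surveys Monogr. 201, 2014.

\bibitem[BL10]{BL10} M.~Behrens and T.~Lawson. Topological automorphic forms. \emph{Mem. Amer. Math. Soc.} 204, 2010.

\bibitem[Bha16]{Bha16} B.~Bhatt. Algebraization and Tannaka duality. \emph{Camb. J. Math.} 4, 2016.

\bibitem[BMS18]{BMS18} B.~Bhatt, M.~Morrow, and P.~Scholze. Integral $p$-adic Hodge theory. \emph{Publ. Math. IH\'ES} 128, 2018.

\bibitem[Bra23]{Bra23} D.~Bragg. Lifts of twisted K3 surfaces to characteristic 0. \emph{Int. Math. Res. Not.}, 2023.

\bibitem[Bri08]{Bri08} O.~Brinon. Repr\'esentations $p$-adiques cristallines et de de Rham dans le cas relatif. \emph{M\'em. Soc. Math. Fr.} 112, 2008.

\bibitem[CS17]{CS17} A.~Caraiani and P.~Scholze. On the generic part of the cohomology of compact unitary Shimura varieties. \emph{Ann. of Math.} 186, 2017.

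\bibitem[Dav23]{Dav23} J.~M. Davies. Uniqueness of real ring spectra up to higher homotopy. arXiv preprint, 2023.

\bibitem[Fal89]{Fal89} G.~Faltings. Crystalline cohomology and $p$-adic Galois-representations. In \emph{Algebraic analysis, geometry, and number theory}, Johns Hopkins Univ. Press, 1989.

\bibitem[GR03]{GR03} O.~Gabber and L.~Ramero. \emph{Almost ring theory}. Lecture Notes in Math. 1800, 2003.

\bibitem[GR24]{GR24} H.~Guo and E.~Reinecke. A prismatic approach to crystalline local systems. \emph{Invent. Math.} 236, 2024.

\bibitem[HL13]{HL13} M.~Hopkins and J.~Lurie. Ambidexterity in $K(n)$-local stable homotopy theory. Preprint, 2013.

\bibitem[Kat81]{Kat81} N.~Katz. Serre--Tate local moduli. In \emph{Surfaces alg\'ebriques}, Lecture Notes in Math. 868, 1981.

\bibitem[Kim15]{Kim15} W.~Kim. The relative Breuil--Kisin classification of $p$-divisible groups and finite flat group schemes. \emph{Int. Math. Res. Not.}, 2015.

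\bibitem[Kis10]{Kis10} M.~Kisin. Integral models for Shimura varieties of abelian type. \emph{J. Amer. Math. Soc.} 23, 2010.

\bibitem[LM20]{LM20} T.~Liu and Y.~S. Moon. Relative crystalline representations and $p$-divisible groups in the small ramification case. \emph{Algebra Number Theory} 14, 2020. arXiv:1902.06546.

\bibitem[Lur18]{Lur18} J.~Lurie. Elliptic cohomology II: Orientations. Preprint, 2018.

\bibitem[Lur19]{Lur19} J.~Lurie. Elliptic cohomology III: Tempered cohomology. Preprint, 2019.

\bibitem[NO85]{NO85} N.~Nygaard and A.~Ogus. Tate's conjecture for K3 surfaces of finite height. \emph{Ann. of Math.} 122, 1985.

\bibitem[Ogu79]{Ogu79} A.~Ogus. Supersingular K3 crystals. \emph{Ast\'erisque} 64, 1979.

\bibitem[Pro18]{Pro18} O.~Y. Propp. Constructing explicit K3 spectra. arXiv:1810.08953, 2018.

\bibitem[Ray74]{Ray74} M.~Raynaud. Sch\'emas en groupes de type $(p,\ldots,p)$. \emph{Bull. Soc. Math. France} 102, 1974.

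\bibitem[Riz06]{Riz06} J.~Rizov. Moduli stacks of polarized K3 surfaces in mixed characteristic. \emph{Serdica Math. J.} 32, 2006.

\bibitem[RW80]{RW80} D.~Ravenel and W.~S. Wilson. The Morava $K$-theories of Eilenberg--MacLane spaces and the Conner--Floyd conjecture. \emph{Amer. J. Math.} 102, 1980.

\bibitem[SAG]{SAG} J.~Lurie. \emph{Spectral algebraic geometry}. Preprint, 2018.

\bibitem[Szy10]{Szy10} M.~Szymik. K3 spectra. \emph{Bull. Lond. Math. Soc.} 42, 2010. arXiv:2002.04879.

\bibitem[Szy11]{Szy11} M.~Szymik. Crystals and derived local moduli for ordinary K3 surfaces. \emph{Adv. Math.} 228, 2011. Preprint version: Brave new local moduli for ordinary K3 surfaces, arXiv:0908.1880.

\bibitem[Tat67]{Tat67} J.~Tate. $p$-divisible groups. In \emph{Proceedings of a conference on local fields}, Springer, 1967.

\end{thebibliography}
\end{document}
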